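\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\theoremstyle{definition}
\newtheorem{exmp}{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}
\title{Finite Hilbert stability of smooth canonical curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $m\ge 7$ we determine which smooth canonical curves have a stable $m$-th Hilbert point. The only exceptions in genus $g$ are the double covers of curves of genus less than $g/(2m+1)$, and these are unstable. In particular, for $g\ge 14$, all smooth canonical curves of genus $g$ have a stable $m$-th Hilbert point exactly when $m\ge (g-1)/2$.
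\end{abstract}

\tableofcontents

\section{Introduction}

All curves in this paper are projective, connected and defined over $\CC$. An embedded curve has one Hilbert point in each degree $m$, so geometric invariant theory (GIT) attaches a sequence of birational models of $\overline{\mathcal M}_g$ to the canonical embedding. To use these models one first has to know which smooth curves they contain.

\begin{defn}
Let $C$ be a smooth non-hyperelliptic curve of genus $g$, which we call a {\em smooth canonical curve}. For $m\ge 2$, its {\em $m$-th Hilbert point} $[C]_m$ is the point of the Grassmannian given by the surjection
$$\Sym^m H^0(C,\omega_C)\longrightarrow H^0(C,\omega_C^{\otimes m}).$$
Its stability refers to the action of ${\rm SL}(g)$ and the Pl\"ucker linearization. {\em Unstable} means not semistable.
\end{defn}

The asymptotic methods of Mumford and Gieseker \cite{Mum,Gie} show that $[C]_m$ is stable for $m\gg0$. They do not decide stability for a given $m$, a problem discussed in \cite{Mor,MS,AFS}. Alper, Fedorchuk and Smyth \cite{AFS} proved that a {\em general} canonical curve is {\em semistable} for every $m\ge2$. They also found that bielliptic curves of genus $g\ge7$ are unstable for $m\le (g-3)/2$, while a general bielliptic curve of odd genus is semistable for $m\ge (g-1)/2$. For $m=2$, Fedorchuk and Jensen \cite{FJ} proved semistability for every Gieseker--Petri general curve. Our first result gives the exact degree from which every smooth canonical curve is stable.

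\begin{thm}\label{t-sharp}
Let $g\ge 14$ and $m\ge2$. If $m\ge (g-1)/2$, then $[C]_m$ is stable for every smooth canonical curve $C$ of genus $g$. If $m<(g-1)/2$, then $[C]_m$ is unstable for some such curve.
\end{thm}

We deduce this in Section \ref{s-ex} from a criterion which decides the question for each individual curve.

\begin{thm}\label{t-main}
Let $C$ be a smooth canonical curve of genus $g\ge4$, and let $m\ge7$. If $C$ is a double cover of a smooth curve of genus $\gamma$ with
$$g>(2m+1)\gamma,$$
then $[C]_m$ is unstable. Otherwise $[C]_m$ is stable.
\end{thm}

So for $m\ge 7$ no smooth canonical curve is strictly semistable, and a curve without involutions is stable whatever its genus. We do not obtain a classification for $2\le m\le 6$. The first assertion of Theorem \ref{t-main} holds for all $m\ge3$, and the second fails for $m=2$ (Example \ref{e-trig}).

Let us describe the proof. A one-parameter subgroup gives a flag in $H^0(\omega_C)$, and we need a monomial basis of $H^0(\omega_C^{\otimes m})$ which uses the small members of the flag often enough. We average the lexicographic basis with a basis that uses the first section as often as possible, in the ratio $(g-1):1$. This ratio leads to a sufficient condition which does not involve $g$ (Proposition \ref{p-average}). Castelnuovo's lemma and Clifford's theorem verify the condition unless a long initial part of the flag is anti-invariant under an involution. For those flags we prove a second estimate using the quotient curve. The two estimates contain the same linear function of the weights with opposite signs, so one of them always applies.

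Filtering by products of members of the flag goes back to \cite{Mum,Gie}. Averages of monomial bases are used in \cite{AFS} for particular singular curves, and our destabilizing subgroup extends the one used there for bielliptic curves. Sorting subsystems of $|\omega_C|$ by the degree of their maps, and applying Castelnuovo's lemma to the birational ones, is also a feature of the work of Lu and Zuo on slope inequalities \cite{LZ}.

\medskip
\noindent{\bf Notations and Conventions.}
Throughout, $C$ is a smooth canonical curve of genus $g\ge4$, and $m\ge7$ unless we say otherwise. We put $R_l=H^0(C,\omega_C^{\otimes l})$, $V=R_1$ and
$$n=g-1,\qquad M=m(2m-1),\qquad M'=m^2+(m-1)^2=M-(m-1),\qquad U=\frac{Mn}{g}.$$
The product of two subspaces of $\bigoplus R_l$ is the span of the products of their elements. We use the following classical facts from \cite[Chapter III]{ACGH}.
\begin{itemize}
\item (Noether) $V^l=R_l$ for all $l$.
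\item (Clifford) A special divisor $D$ with $h^0(D)\ge i+1\ge1$ on a smooth curve has degree at least $2i$. On a non-hyperelliptic curve the inequality is strict unless $D$ is trivial or canonical.
\item (General position) A general hyperplane meets an irreducible nondegenerate curve of degree $e$ in $\PP^i$ in $e$ distinct points, any $i$ of which are independent.
\item (Castelnuovo) These points impose at least $\min\{e,\,l(i-1)+1\}$ conditions on forms of degree $l$.
\end{itemize}

\section{Hilbert weight}\label{s-weight}

In this section we recall the numerical criterion and estimate how often each section occurs in the lexicographic basis. We then average two bases to obtain a lower bound for the Hilbert--Mumford index.

\subsection{The numerical criterion}

A {\em weighted basis} is a basis $s_0,\dots,s_n$ of $V$ together with integers $\rho_0\le\dots\le\rho_n$ which are not all equal. The weight of a monomial $\prod s_i^{a_i}$ is $\sum a_i\rho_i$. Let $W$ be the smallest total weight of a set of monomials of degree $m$ which gives a basis of $R_m$, and put
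$$\mu=U\sum_{i=0}^n\rho_i-W.$$
Since $m\dim R_m=Ug$, adding a constant to all the weights does not change $\mu$. The Hilbert--Mumford criterion \cite[Section 4.B]{HM} says that $[C]_m$ is stable (resp.\ semistable) if and only if $\mu>0$ (resp.\ $\mu\ge0$) for every weighted basis.

Write $V_i=\langle s_0,\dots,s_i\rangle$. The span in $R_m$ of the monomials of weight at most $t$ depends only on the flag $V_\bullet$ and the weights. These spans determine $W$, so we may replace the $s_i$ by any basis giving the same flag.

Put $\Delta_r=\rho_{r+1}-\rho_r\ge0$. For real numbers $u_0,\dots,u_n$ with sum $Ug$, summation by parts gives
\begin{equation}\label{e-abel}
U\sum_{i=0}^n\rho_i-\sum_{i=0}^n u_i\rho_i=\sum_{r=0}^{n-1}\Delta_r\bigl(u_0+\dots+u_r-U(r+1)\bigr).
\end{equation}
For a set $\sB$ of monomials, we therefore let $c_r(\sB)$ be the sum of their degrees in the variables $s_0,\dots,s_r$.

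\subsection{Standard monomials}\label{ss-standard}

In this subsection $s_0,\dots,s_p$ is any linearly independent sequence in $V$, and again $V_i=\langle s_0,\dots,s_i\rangle$. Let
$$F_i=\CC(s_1/s_0,\dots,s_i/s_0)\subset\CC(C).$$
For $i\ge1$, let $e_i$ be the degree of the image of $C$ in $\PP^i$ under $V_i$, and put
$$h_i(l)=\min\{e_i,\ l(i-1)+1\}\qquad (l\ge1).$$
We set $h_0(l)=0$. Then $h_i(1)=i$ and $h_i(l)\ge i$.

\begin{lem}\label{l-cast}
Let $i,l\ge1$, and let $X\subset R_{l-1}$ be a subspace with $XV_i\supset V_{i-1}^l$. Then $\dim XV_i\ge\dim X+h_i(l)$.
\end{lem}
\begin{proof}
A general $s\in V_i$ cuts out $e_i$ points on the image curve. Choose a point of $C$ over each of them. These points lie outside the base locus of $V_i$, and by Castelnuovo's lemma evaluation at them has rank at least $h_i(l)$ on $V_i^l$. Since $V_i=V_{i-1}\oplus\CC s$, it has the same rank on $V_{i-1}^l\subset XV_i$. Its kernel on $XV_i$ contains $sX$.
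\end{proof}

Order the monomials of degree $l$ by comparing the exponents of $s_p$, then those of $s_{p-1}$, and so on. A monomial is {\em standard} if its image in $R_l$ is not a linear combination of smaller monomials. Let $\sB_i^l$ be the set of standard monomials of degree $l$ in $s_0,\dots,s_i$. It is a basis of $V_i^l$, and $\sB_i^l\subset\sB_{i+1}^l$.

\begin{lem}\label{l-standard}
Let $l\ge1$.
\begin{enumerate}
\item[(1)] For $r\le p$ we have $\dim V_r^l\ge1+\sum_{k=1}^lh_r(k)\ge lr+1$.
\item[(2)] For $r<p$ we have
\begin{align*}
c_r(\sB_{r+1}^l)&=\sum_{b=0}^{l-1}\dim V_r^{l-b}V_{r+1}^b\\
&\ge l+\sum_{k=1}^l\bigl(k\,h_r(k)+(l-k)\,h_{r+1}(k)\bigr)\ \ge\ l^2r+\frac{l(l+1)}2.
\end{align*}
\item[(3)] If $r<p$, $b\le l$ and $b<[F_{r+1}:F_r]$, then $s_{r+1}^b\sB_r^{l-b}\subset\sB_{r+1}^l$ and
$$V_r^{l-b}V_{r+1}^b=\bigoplus_{k=0}^b s_{r+1}^kV_r^{l-k}.$$
\end{enumerate}
\end{lem}
\begin{proof}
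Start from $R_0$, multiply $b$ times by $V_{r+1}$, and then $l-b$ times by $V_r$. Lemma \ref{l-cast} gives
$$\dim V_r^{l-b}V_{r+1}^b\ge1+\sum_{k=1}^bh_{r+1}(k)+\sum_{k=b+1}^lh_r(k).$$
This proves (1) and the inequalities in (2).

The monomials in $s_0,\dots,s_{r+1}$ of degree at most $b$ in $s_{r+1}$ form an initial segment for our order. Hence the standard ones among them are a basis of $V_r^{l-b}V_{r+1}^b$. A standard monomial of degree $b'$ in $s_{r+1}$ is thus counted $l-b'$ times in the first sum in (2), which proves the equality.

For (3), consider a relation on $C$ of degree at most $b$ in $s_{r+1}$, whose coefficients are forms in $s_0,\dots,s_r$. As $b<[F_{r+1}:F_r]$, every coefficient vanishes on $C$. This gives the direct sum. It also shows that if $s_{r+1}^bx$ is a combination of smaller monomials, with $x$ a monomial in $s_0,\dots,s_r$, then so is $x$.
\end{proof}

\subsection{An average of two bases}

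We return to a weighted basis of $V$. For $0\le r<n$ define
\begin{equation}\label{e-sigma}
\sigma_r=c_r(\sB_n^m)-M(r+1)+(m-1)^2=c_r(\sB_n^m)-Mr-(m^2+m-1).
\end{equation}

\begin{prop}\label{p-average}
We have $g\mu>n\sum_{r=0}^{n-1}\Delta_r\sigma_r$. In particular, $\mu>0$ if every $\sigma_r\ge0$.
\end{prop}
\begin{proof}
Build a monomial basis $\sB'$ of $R_m$ step by step along the chain
$$s_0^mR_0\subset s_0^{m-1}R_1\subset\dots\subset R_m,$$
using multiples of $s_0^a$ for the subspace $s_0^aR_{m-a}$. For every $r$,
$$c_r(\sB')\ge c_0(\sB')\ge\sum_{l=0}^{m-1}\dim R_l=(m-1)^2n+2.$$
Both $\sB_n^m$ and $\sB'$ have weight at least $W$. Apply \eqref{e-abel} to each, and add the results with coefficients $n$ and $1$. Since $gU=Mn$, we get
$$g\mu\ge\sum_r\Delta_r\bigl(n\,c_r(\sB_n^m)+c_r(\sB')-Mn(r+1)\bigr)\ge\sum_r\Delta_r(n\sigma_r+2).$$
At least one $\Delta_r$ is positive.
\end{proof}

\section{Subsystems of the canonical system}\label{s-sub}

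Fix a weighted basis, and let $j$ be the smallest index with $F_j=\CC(C)$. Then $2\le j\le n$. In this section we estimate $\sigma_r$, first for $r\ge j$, and then for $r<j$ according to the degree $[F_j:F_{j-1}]$.

\subsection{Birational subsystems}

For $i\ge j$, the number $e_i$ is the degree of the moving part of $V_i$. Clifford's theorem therefore gives
\begin{equation}\label{e-cliff}
e_i\ge2i+1\quad(j\le i<n),\qquad e_n=2n.
\end{equation}

\begin{prop}\label{p-bir}
Let $j\le r<n$. Then $\sigma_r\ge0$. If moreover $3r\ge n+4$, then $\sigma_r\ge(m-1)(n-r)$.
\end{prop}
\begin{proof}
For $i\ge j$ we have $h_i(1)=i$ and $h_i(2)=2i-1$. For $k\ge3$ write $h_i(k)=2i+\epsilon_i(k)$, so that $\epsilon_i(k)\ge0$. Lemma \ref{l-standard}(2) becomes
$$c_r(\sB_n^m)\ge Mr+(m-1)^2+S,\qquad S=\sum_{k=3}^m\bigl(k\,\epsilon_r(k)+(m-k)\,\epsilon_{r+1}(k)\bigr).$$
Thus $\sigma_r\ge S-3m+2$. By \eqref{e-cliff} and $r\ge2$, we have $\epsilon_r(k)\ge1$ for $k\ge4$. Hence
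$$\sigma_r\ge\frac{m(m+1)}2-6-3m+2=\frac{m^2-5m-8}{2}>0.$$

Now assume $3r\ge n+4$ and let $i\in\{r,r+1\}$. We claim that $\epsilon_i(k)\ge(n-i)/2$ for $k\ge3$. First,
$$k(i-1)+1-2i\ge i-2\ge(n-i)/2.$$
Next, let $D$ be a divisor in the moving part of $V_i$. Then $h^0(2D)\ge\dim V_i^2\ge3i$. If $2D$ is nonspecial, Riemann--Roch gives $2e_i-n\ge3i$. If it is special, Clifford's theorem gives $e_i\ge3i-1$. In both cases $e_i-2i\ge(n-i)/2$, which proves the claim.

Writing $c=n-r$, we obtain
$$\sigma_r\ge\Bigl(\frac{m(m+1)}2-3\Bigr)\Bigl\lceil\frac c2\Bigr\rceil+\frac{(m-2)(m-3)}2\Bigl\lfloor\frac c2\Bigr\rfloor-3m+2.$$
For $c=1$ the right side is $(m^2-5m-2)/2\ge m-1$. It grows by at least $m-1$ when $c$ grows by one.
\end{proof}

\subsection{Covers of degree at least three}

\begin{prop}\label{p-three}
If $[F_j:F_{j-1}]\ge3$, then $\sigma_r\ge0$ for all $r<j$.
\end{prop}
\begin{proof}
Put $P=m^2+(m-1)^2+(m-2)^2$, so that $P-M=m^2-5m+5>0$. By Lemma \ref{l-standard}(3), $\sB_n^m$ contains the disjoint sets $s_j^b\sB_{j-1}^{m-b}$ for $b=0,1,2$. If $r\le j-2$, we apply Lemma \ref{l-standard}(2) to each of them and find
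$$c_r(\sB_n^m)\ge Pr+\frac{3m^2-3m+2}2.$$
Hence $\sigma_r\ge(m^2-5m+4)/2>0$.

Let $r=j-1$. By Lemma \ref{l-standard}(1) and (3),
$$\dim V_r^m\ge mr+1,\quad \dim V_r^{m-1}V_j\ge(2m-1)r+2,\quad \dim V_r^aV_j^2\ge(3a+3)r+3.$$
For $a\ge1$, each further multiplication of $V_r^aV_j^2$ by $V_j$ raises the dimension by at least $\min\{e_j,4r+1\}$, by Lemma \ref{l-cast}. Write this minimum as $3r+\delta$. The moving part of $V_r$ has degree at least $3r$, so $e_j\ge3r$ and $\delta\ge0$. If $r=1$, then $j=2<n$, and \eqref{e-cliff} gives $\delta=2$. We have shown that
$$\dim V_r^{m-b}V_j^b\ge(3m-3)r+3+(b-2)\delta\qquad(2\le b\le m-1).$$
Summing over $b$ as in Lemma \ref{l-standard}(2), we get $c_r(\sB_n^m)\ge Pr+3m-3+\binom{m-2}2\delta$. Therefore
$$\sigma_r\ge(m^2-5m+5)r-(m^2-2m+2)+\binom{m-2}2\delta.$$
The right side is at least $m^2-8m+8$ for $r\ge2$, and equals $m^2-8m+9$ for $r=1$. Both numbers are positive.
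\end{proof}

\subsection{Covers of degree two}

The next lemma is in the setting of Subsection \ref{ss-standard}.

\begin{lem}\label{l-quot}
Let $s_0,\dots,s_p\in V$ be independent, and suppose that $F_p$ is the function field of a curve of genus $\gamma\ge1$. For $0\le r\le p$ put
$$E_r=c_r(\sB_p^m)+c_r(\sB_p^{m-1})-M'(r+1).$$
\begin{enumerate}
\item[(1)] If $F_r\ne F_p$, then $E_r\ge2mr$.
\item[(2)] If $F_r=F_p$, then $r\ge2$. With $\eta=\min\{r-1,\gamma\}$ we have
$$\dim V_r^l\ge lr+1+(l-1)\eta\quad(l\ge1),\qquad E_r\ge2(m-1)^2(\eta-1).$$
If in addition $r<p$, then $E_r\ge(m-1)^2(2\eta-1)$.
\end{enumerate}
In particular, $E_r\ge0$ for all $r$.
\end{lem}
\begin{proof}
Write $E_r=E_r(m)+E_r(m-1)$, where $E_r(l)=c_r(\sB_p^l)-l^2(r+1)$. Let $j'$ be the smallest index with $F_{j'}=F_p$. As $F_1$ is rational, $j'\ge2$.

(1) The set $\sB_p^l$ contains $\sB_{j'-1}^l$ and $s_{j'}\sB_{j'-1}^{l-1}$. For $r\le j'-2$, Lemma \ref{l-standard}(2) gives $E_r(l)\ge(l-1)^2r$. For $r=j'-1$, Lemma \ref{l-standard}(1) gives
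$$E_r(l)\ge l(lr+1)+(l-1)\bigl((l-1)r+1\bigr)-l^2(r+1)=(l-1)^2(r-1).$$
Since $(m-1)^2+(m-2)^2\ge4m$, this proves (1) except when $r=1$ and $j'=2$. In that case $e_2\ge3$ and $\dim V_1^aV_2=2a+3$. So Lemma \ref{l-cast} gives $\dim V_1^{l-b}V_2^b\ge2l+b$ for $1\le b<l$. Together with $\dim V_1^l=l+1$, this yields $E_1(l)\ge(l-1)(l-2)/2$. Hence $E_1\ge(m-2)^2\ge2m$.

(2) For $i\ge j'$, Clifford's theorem and Riemann--Roch on the curve of genus $\gamma$ give $e_i\ge i+\min\{i,\gamma\}$. Thus $h_i(k)\ge i+\eta$ for $i\ge r$ and $k\ge2$. Lemma \ref{l-standard}(1) gives the bound on $\dim V_r^l$. As $c_r(\sB_p^l)\ge l\dim V_r^l$, it follows that $E_r(l)\ge l(l-1)(\eta-1)$. If $r<p$, Lemma \ref{l-standard}(2) improves this by $l(l-1)/2$. Finally, $m(m-1)+(m-1)(m-2)=2(m-1)^2$.
\end{proof}

\begin{prop}\label{p-two}
Suppose that $[F_j:F_{j-1}]=2$, and let $\gamma$ be the genus of $F_{j-1}$. Then $\sigma_r\ge-(m-1)(r+1)$ for all $r<j$. If $j\le(m-1)\gamma$, then $\sigma_r\ge0$ for all $r<j$.
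\end{prop}
\begin{proof}
As $C$ is not hyperelliptic, $\gamma\ge1$. The set $\sB_n^m$ contains $\sB_{j-1}^m$ and $s_j\sB_{j-1}^{m-1}$. With $p=j-1$ in Lemma \ref{l-quot}, we obtain
$$\sigma_r\ge E_r-(m-1)(r+2-m).$$
Since $E_r\ge0$, this proves the first assertion. It also gives $\sigma_r\ge0$ in case (1) of the lemma, and in case (2) when $\eta=r-1$. If $\eta=\gamma$ and $j\le(m-1)\gamma$, then $r+2-m\le(m-1)(\gamma-1)$, and again $\sigma_r\ge0$.
\end{proof}

\section{Double covers and stability}\label{s-double}

The only flags not yet covered are those in Proposition \ref{p-two} with $j>(m-1)\gamma$. In this section we treat them with bases adapted to the double cover, and then prove Theorem \ref{t-main}.

Let $\pi:C\to\Gamma$ be a double cover of a smooth curve of genus $\gamma\ge1$. Write $\pi_*\sO_C=\sO_\Gamma\oplus N^{-1}$ and $L=\omega_\Gamma\otimes N$. Then $\omega_C=\pi^*L$ and $\deg L=n$. The involution decomposes $R_l$ into eigenspaces
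$$R_l=H^0(\Gamma,L^l)\oplus H^0(\Gamma,L^{l-1}\otimes\omega_\Gamma).$$
For $l=1$ these are the anti-invariant forms $V^-$ and the invariant forms $V^+$, of dimensions $g-\gamma$ and $\gamma$. For $l=m$ we call them $R'$ and $R''$. By Riemann--Roch,
$$\dim R'=mn-\gamma+1,\qquad \dim R''=(m-1)n+\gamma-1.$$
Define
$$u^+=\frac{\dim R''}{\gamma},\qquad u^-=\frac{Mn-\dim R''}{g-\gamma}.$$
Then $\gamma u^++(g-\gamma)u^-=Ug$. Using $M=(m-1)(2m+1)+1$, we find for every $m\ge2$ that
\begin{equation}\label{e-wall}
g\gamma(U-u^+)=(m-1)n\bigl((2m+1)\gamma-g\bigr)+g-\gamma.
\end{equation}

\begin{prop}\label{p-unstable}
Let $m\ge2$. If the right side of \eqref{e-wall} is negative, then $[C]_m$ is unstable. For $m\ge3$, it is negative when $g>(2m+1)\gamma$ and positive otherwise.
\end{prop}
\begin{proof}
Give weight $0$ to a basis of $V^-$ and weight $1$ to a basis of $V^+$. Monomials of weight zero lie in $R'$, so $W\ge\dim R''$ and $\mu\le\gamma(U-u^+)$. The last assertion holds because $0<g-\gamma<(m-1)n$ for $m\ge3$.
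\end{proof}

For the converse we need one more estimate for products, this time on $\Gamma$.

\begin{lem}\label{l-canonical}
Let $A\subset H^0(\Gamma,L)$ have dimension $r+1$, with $r\ge\gamma$, and suppose that it maps $\Gamma$ birationally onto its image. Let $B\subset H^0(\Gamma,\omega_\Gamma)$ have dimension $i+1$. If $l\ge2$ and $A^l\subset X\subset H^0(\Gamma,L^l)$, then $\dim XB\ge\dim X+2i$.
\end{lem}
\begin{proof}
We may assume $i\ge1$. Take a general $t\in B$, and consider its zeros outside the base locus of $B$. They contain two disjoint sets $D_1,D_2$ of $i$ points, each of which spans the hyperplane $t=0$ under the map to $\PP^i$ given by $B$. Indeed, if this map is birational onto its image, we use Clifford's theorem and general position. Otherwise we take $i$ independent points of the hyperplane section of the image, and two preimages of each.

Each $D_k$ determines $[t]$, which varies in a space of dimension $i$. So for general $t$, each $D_k$ avoids any given proper closed subset of $\Gamma^i$. Since $i\le\gamma-1\le r-1$, general position for $A$ shows that $D_k$ imposes independent conditions on $A$, and that its span in $\PP^r$ contains the image of no other point of $\Gamma$. Also $D_1\cup D_2$ contains no base point of $A$.

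Given $z\in D_1$, there is therefore a section in $A$ vanishing on $D_1\setminus\{z\}$, and another vanishing on $D_2$, neither of which vanishes at $z$. The same holds with $D_1$ and $D_2$ exchanged. Hence evaluation on $D_1\cup D_2$ has rank $2i$ on $A^2$, and so on $XB$. Its kernel contains $tX$.
\end{proof}

\begin{prop}\label{p-eigen}
Assume $g>m\gamma$. Let $s_0,\dots,s_n$ be a weighted basis such that $\{s_i\}_{i\in I}$ is a basis of $V^-$. Then
$$W\le u^-\sum_{i\in I}\rho_i+u^+\sum_{i\notin I}\rho_i.$$
\end{prop}
\begin{proof}
Put $p=n-\gamma$, so that $p\ge(m-1)\gamma\ge6\gamma$. Keeping their order, call the basis vectors in $V^-$ $x_0,\dots,x_p$ and the others $y_0,\dots,y_{\gamma-1}$. Let $A_r=\langle x_0,\dots,x_r\rangle$, and let $B_i\subset V^+$ be spanned by the invariant parts of $y_0,\dots,y_i$. In this proof $F_r$, $\sB_r^l$ and $c_r$ refer to the sequence $x_0,\dots,x_p$.

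As $L$ is very ample, $F_p=\CC(\Gamma)$. Lemma \ref{l-quot}(2) and Riemann--Roch give $A_p^l=H^0(\Gamma,L^l)$. Thus we obtain a monomial basis of $R_m$ from a monomial basis of $A_p^m=R'$, together with monomials of degree one in the $y_i$ whose projections form a basis of $R''$. Any such basis has total degree $(p+1)u^-$ in the $x_r$ and $\gamma u^+$ in the $y_i$. We construct two of them.

\smallskip
{\em Step 1: the first basis.} Put
$$\theta=\frac{m(\gamma-1)}{p+1},\qquad \kappa=2(m-1)\theta,\qquad \nu(r)=\max\bigl\{0,\ \gamma-1-\lfloor\theta(p-r)\rfloor\bigr\}.$$
A direct calculation gives $u^-=M'+\kappa$. We have $\theta<2$ and $\kappa\le2m(1-1/\gamma)$, so $u^-\le2m^2+1$. The function $\nu$ is nondecreasing, and $\nu(p)=\gamma-1$.

Let $q$ be the smallest index with $\nu(q)>0$, or $q=p$ if $\gamma=1$. For $r\ge q$ we have
$$r>p-\frac{p+1}m\ge\frac{7p}{12}\ge\frac n2\ge\gamma+1.$$
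A subsystem of $|L|$ of projective dimension greater than $n/2$ is birational. So Lemma \ref{l-quot}(2), with $\eta=\gamma$, and Lemma \ref{l-canonical} both apply to $A_r$ for $r\ge q$.

Consider the increasing chain in $R''$ which starts at $A_q^{m-1}B_0$, runs through
$$A_r^{m-1-b}A_{r+1}^bB_{\nu(r)}\qquad(q\le r<p,\ \ 0\le b\le m-1),$$
and ends at $A_p^{m-1}B_{\gamma-1}$. By Lemma \ref{l-canonical}, the last space is all of $R''$. Start with $y_0\sB_q^{m-1}$ and extend it along the chain, at each step using the monomials which define that step. Adding $\sB_p^m$, we get a basis $\sC$ of $R_m$.

For $r<q$ we have $c_r(\sC)\ge c_r(\sB_q^m)+c_r(\sB_q^{m-1})$. For $q\le r<p$, counting as in Lemma \ref{l-standard}(2) and using Lemma \ref{l-canonical}, we have
\begin{align*}
c_r(\sC)&\ge c_r(\sB_{r+1}^m)+\sum_{b=0}^{m-2}\dim A_r^{m-1-b}A_{r+1}^bB_{\nu(r)}\\
&\ge c_r(\sB_{r+1}^m)+c_r(\sB_{r+1}^{m-1})+2(m-1)\nu(r).
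\end{align*}
For $r<p$ put $E'_r=c_r(\sC)-M'(r+1)$, and apply Lemma \ref{l-quot} to the sequence ending at $x_q$ or $x_{r+1}$ respectively. If $F_r\ne F_p$ or $r\le\gamma$, then
\begin{equation}\label{e-low}
E'_r\ge2mr,
\end{equation}
because $(m-1)^2(2r-3)\ge2mr$ for $r\ge2$. For all other $r<p$, the inequality $\nu(r)\ge\gamma-1-\theta(p-r)$ gives
\begin{equation}\label{e-high}
E'_r\ge(m-1)^2(2\gamma-1)+2(m-1)\nu(r)\ge(m-1)^2+\kappa(r+1).
\end{equation}

\smallskip
{\em Step 2: the second basis.} For $l=m$ and $l=m-1$, build a monomial basis of $A_p^l$ along the chain of subspaces $x_0^aA_p^{l-a}$. Multiply the second basis by $y_0$. Adding $2\gamma-2$ monomials of degree one in the $y_i$, we get a basis $\sC'$ of $R_m$. As $\dim A_p^k\ge k(p+1)$, we have for every $r$
$$c_r(\sC')\ge\sum_{k=0}^{m-1}\dim A_p^k+\sum_{k=0}^{m-2}\dim A_p^k\ge(m-1)^2(p+1).$$
We will average $\sC$ and $\sC'$ in the ratio $1:\lambda$, where $\lambda=1/(2p+2)$.

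\smallskip
{\em Step 3: the variables $x_r$.} We claim that
\begin{equation}\label{e-x}
c_r(\sC)+\lambda c_r(\sC')\ge(1+\lambda)u^-(r+1)\qquad(r<p).
\end{equation}
By Step 2, it suffices to show that
$$E'_r+\tfrac12(m-1)^2\ge(\kappa+\lambda u^-)(r+1).$$
We have $\lambda u^-\le(2m^2+1)/(2(m-1)\gamma)\le2m/\gamma$, so $\kappa+\lambda u^-\le2m$. When \eqref{e-low} holds, the claim now follows from $(m-1)^2\ge4m$. When \eqref{e-high} holds, it follows from $\lambda(r+1)\le\frac12$ and $3(m-1)^2\ge2m^2+1$.

\smallskip
{\em Step 4: the variables $y_i$.} Let $0\le i\le\gamma-2$ and $t=\gamma-1-i$. Let $T$ and $T'$ be the numbers of monomials in $\sC$ and $\sC'$ which involve one of $y_{i+1},\dots,y_{\gamma-1}$. We claim that
\begin{equation}\label{e-y}
T+\lambda T'\le(1+\lambda)u^+t.
\end{equation}
Let $r$ be the smallest index with $\nu(r)>i$. Then $\theta(p-r)<t$, and
$$\gamma-1-\nu(r-1)\le\theta(p-r+1)<t+2\le3t.$$
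The space $A_r^{m-1}B_{\nu(r-1)}$ occurs in the chain of Step 1, and the monomials chosen up to that point involve no $y_k$ with $k>i$. So $T$ is at most its codimension in $R''$. By Lemmas \ref{l-quot}(2) and \ref{l-canonical},
$$T\le(m-1)(p-r)+2\bigl(\gamma-1-\nu(r-1)\bigr)\le t\Bigl(\frac{p+1}{\gamma-1}+6\Bigr)\le\frac{3t(p+1)}{\gamma}.$$
Since $u^+\ge6(p+1)/\gamma$, this is at most $u^+t/2$. Also $\lambda T'\le\lambda(2\gamma-2)<1\le u^+t/2$. This proves \eqref{e-y}.

\smallskip
Finally, sum by parts as in \eqref{e-abel}, separately for the $x_r$ and for the $y_i$. By \eqref{e-x} and \eqref{e-y}, the averaged weight of $\sC$ and $\sC'$ is at most $u^-\sum_{i\in I}\rho_i+u^+\sum_{i\notin I}\rho_i$. It is at least $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
The first assertion is Proposition \ref{p-unstable}. Assume that $g\le(2m+1)\gamma$ whenever $C$ is a double cover of a curve of genus $\gamma$. Fix a weighted basis, and let $j$ be as in Section \ref{s-sub}. We must show that $\mu>0$.

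By Propositions \ref{p-average}--\ref{p-two}, we may assume that $F_{j-1}=\CC(\Gamma)$ for a double cover $C\to\Gamma$, and that $j>(m-1)\gamma$, where $\gamma$ is the genus of $\Gamma$. Since $\dim V_{j-1}=j>\gamma$, the space $V_{j-1}$ contains a nonzero anti-invariant form. Ratios of its elements are invariant, so $V_{j-1}\subset V^-$. In particular $g\ge j+\gamma>m\gamma$. Put
$$\Lambda=\sum_{r=j}^{n-1}\Delta_r(n-r)-\sum_{r=0}^{j-1}\Delta_r(r+1).$$

For $r\ge j$ we have $3r\ge3(m-1)\gamma+3\ge(2m+1)\gamma+3\ge n+4$. So Propositions \ref{p-average}, \ref{p-bir} and \ref{p-two} give
\begin{equation}\label{e-first}
g\mu>n(m-1)\Lambda.
\end{equation}

On the other hand, without changing the flag we can arrange that some subset $\{s_i\}_{i\in I}$ is a basis of $V^-$. Then $I$ contains $0,\dots,j-1$. By \eqref{e-wall} we have $u^+<U$, and hence $\alpha:=u^--U>0$. Set $u_i=u^-$ for $i\in I$ and $u_i=u^+$ otherwise. The number
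$$u_0+\dots+u_r-U(r+1)=\sum_{i>r}(U-u_i)$$
equals $\alpha(r+1)$ for $r<j$, and is at least $-\alpha(n-r)$ for every $r$. Proposition \ref{p-eigen} and \eqref{e-abel} therefore give
\begin{equation}\label{e-second}
\mu\ge-\alpha\Lambda.
\end{equation}
If $\Lambda\ge0$, then $\mu>0$ by \eqref{e-first}. If $\Lambda<0$, then $\mu>0$ by \eqref{e-second}.
\end{proof}

\section{Examples}\label{s-ex}

We now apply Theorem \ref{t-main} to some familiar classes of curves. Recall the Castelnuovo--Severi inequality. Suppose that a curve of genus $g$ has maps of degrees $d_1,d_2$ to curves of genera $g_1,g_2$, and that the map to their product is birational onto its image. Then $g\le d_1g_1+d_2g_2+(d_1-1)(d_2-1)$.

\subsection{Double covers}

\begin{proof}[Proof of Theorem \ref{t-sharp}]
If $m\ge(g-1)/2$, then $m\ge7$ and $g\le(2m+1)\gamma$ for every $\gamma\ge1$. So Theorem \ref{t-main} gives stability.

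If $m<(g-1)/2$, let $C$ be a double cover of an elliptic curve branched at $2g-2$ points. By the Castelnuovo--Severi inequality it is not hyperelliptic. For $m\ge3$ it is unstable by Proposition \ref{p-unstable}. For $m=2$ the right side of \eqref{e-wall} is $(g-1)(6-g)<0$, and the same proposition applies.
\end{proof}

\begin{exmp}
For $g=100$ and $m\ge7$, the unstable smooth canonical curves are exactly the double covers of curves of genus at most $\gamma_m$, where
$$\begin{array}{c|cccccc}
m&7&8,\,9&10,\,11&12\text{--}16&17\text{--}24&25\text{--}49\\ \hline
\gamma_m&6&5&4&3&2&1
\end{array}$$
For $m\ge50$ there are none.
\end{exmp}

\subsection{Trigonal curves}

\begin{exmp}\label{e-trig}
If a trigonal canonical curve is a double cover of a curve of genus $\gamma$, then $g\le2\gamma+2$ by the Castelnuovo--Severi inequality. Hence every smooth trigonal canonical curve of genus $g\ge4$ is stable for all $m\ge7$.

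The situation for $m=2$ is different, as is known from \cite{FJ}. The curve lies on a rational normal scroll of type $(a,b)$, with $a\le b$ and $a+b=g-2$, and the quadrics through the curve are those through the scroll. Thus $V=V'\oplus V''$ with summands of dimensions $a+1$ and $b+1$, and $R_2=V'^2\oplus V'V''\oplus V''^2$ with summands of dimensions $2a+1$, $a+b+1$ and $2b+1$. Giving weight $1$ to $V'$ and weight $0$ to $V''$, we find
$$\mu=\frac{6(g-1)(a+1)}g-(5a+b+3)=-\frac{(g-3)(b-a)}g.$$
So $[C]_2$ is unstable whenever $a<b$.
\end{exmp}

\end{document}
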